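\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Negative Einstein metrics in odd dimensions]{Negative Einstein metrics on simply connected manifolds of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed simply connected spin $5$-manifold admits Einstein metrics of negative scalar curvature after connected sum with sufficiently many copies of $S^2\times S^3$. The manifolds $\#_b(S^2\times S^3)$, $b\geq3$, turn out to carry Einstein metrics of both signs. We also construct closed simply connected negative Einstein manifolds in every odd dimension $n\geq5$. The metrics are obtained by gluing scaled Schwarzschild instantons along short geodesics in quotients of $\Hy^3\times\Hy^2\times\dots\times\Hy^2$.
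\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,g)$ be a closed Einstein manifold of negative scalar curvature. If the dimension is even, the Aubin-Yau theorem provides many examples in which $X$ is simply connected.

In odd dimensions the picture is quite different. The familiar sources of examples are locally symmetric spaces, the Dehn fillings of M. Anderson and R. Bamler \cite{A06,Ba12}, branched covers of the kind introduced by J. Fine and B. Premoselli \cite{FP20}, and products involving these. All of them have infinite fundamental group. To our knowledge it has remained open whether a simply connected example exists in any odd dimension.

This problem is tied to two questions in \cite{Be87}. The first asks which closed manifolds of dimension at least five admit an Einstein metric. For simply connected $5$-manifolds the main existence results come from Sasakian geometry, and J. Koll\'ar showed that only a short list of torsion groups in $H_2$ can occur there \cite{K05}. The second asks whether the smooth manifold determines the sign of the Einstein constant. F. Catanese and C. LeBrun found counterexamples in dimensions $8,12,16,\dots$ \cite{CL97}, and LeBrun and M. Li have recently found many more in the same dimensions \cite{LL26}. By Myers' theorem, a counterexample of odd dimension requires a negative Einstein manifold with finite fundamental group.

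Our main result is the following.

\begin{thm}\label{MT}
For every finite abelian group $T$ there is a number $b(T)$ with the following property. Let $X$ be a closed simply connected $5$-manifold such that
\begin{itemize}
\item $X$ is spin or, more generally, $W_3(X)=0$;
\item the torsion subgroup of $H_2(X;\Z)$ is isomorphic to $T$, and $b_2(X)\geq b(T)$.
\end{itemize}
Then $X$ admits infinitely many pairwise non-isometric metrics with $\Ric=-2g$. When $T=0$ it suffices that $b_2(X)\geq3$ in the spin case, and $b_2(X)\geq4$ in the non-spin case.
\end{thm}

\begin{cor}\label{signs}
For every $b\geq3$ the manifold $\#_b(S^2\times S^3)$ admits Einstein metrics of both signs. Closed simply connected manifolds with Einstein metrics of both signs exist in every dimension $n\geq5$, with the possible exceptions of $6$, $7$ and $11$.
\end{cor}

The same construction answers the existence question in all odd dimensions.

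\begin{thm}\label{odd}
For every odd $n\geq5$ there is a closed simply connected $n$-manifold with a negative Einstein metric. More generally, the fundamental group can be any finitely presented group.
\end{thm}

The proofs follow the scheme used by C. Spotti to smooth nodal K\"ahler-Einstein Del Pezzo surfaces \cite{Sp14}. A degenerating region is replaced by a scaled Ricci-flat space, the linearized equation is inverted uniformly in weighted H\"older spaces by a blow-up argument, and the implicit function theorem is applied. Here a very short closed geodesic takes the place of the node, and the Riemannian Schwarzschild space $\R^2\times S^{n-2}$ takes the place of the Eguchi-Hanson space. Topologically this is a surgery which kills the geodesic. It is useful because hyperbolic $3$-manifolds can have fundamental groups normally generated by arbitrarily short geodesics, and because this property passes to suitable flat bundles over them.

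Two features have no counterpart in \cite{Sp14}. The background collapses, so the inverse of its linearized operator is only bounded by a negative power of the length of the geodesic. We compensate by using different weights on the domain and on the target. Moreover the instanton has a cokernel, which measures its acceleration. We remove this obstruction by moving the instanton, the restoring force being supplied by the holonomy of the geodesic.

Obstructed gluing of Einstein metrics was developed by O. Biquard \cite{Bi13}. The idea of inserting a small black hole along a geodesic comes from general relativity; see P. Hintz \cite{H23} for the Lorentzian problem. In dimension four, positive Einstein metrics on connected sums of $S^2\times S^2$ have recently been constructed using torus symmetry \cite{O26,LS26,CS26}. No symmetry is imposed in our gluing.

Section 2 contains the statement of a general gluing theorem and the construction of the pre-glued metric. The gluing theorem is proved in Section 3. In Section 4 we build the backgrounds and deduce the results above. Section 5 describes the limits of the method.

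\section{Construction of the approximate Einstein metric}

We fix a symmetric space $\X$ of non-compact type, of dimension $n\geq5$, with $\Ric=-2g$. We also fix $\alpha\in(0,1)$ and put
$$p=n-3,\qquad q=n-2,\qquad \beta=4\pi/p .$$
On an Einstein manifold, $P=\nabla^*\nabla-2\mathring R$ denotes the Einstein operator on symmetric $2$-tensors. On functions $\Delta=\operatorname{div}\nabla$.

Let $\gamma$ be a closed geodesic, parametrized with constant speed by $\tau\in\R/\beta\Z$. An orthonormal framing $(e_a)$ of its normal bundle is called \emph{$\theta$-twisted} if $\nabla_\tau e_a=\sum_bA_{ba}e_b$ for a constant skew matrix $A$ such that
$$\tfrac13\theta|x|\leq|Ax|\leq\theta|x|\qquad\text{for all }x\in\R^{n-1}.$$

\begin{thm}\label{GT}
There is $\theta_0=\theta_0(\X)>0$ with the following property. Let $0<\theta\leq\theta_0$. Let $W_k$ be a sequence of closed manifolds locally isometric to $\X$, each containing $N$ simple closed geodesics with $\theta$-twisted framings. Suppose that, for a sequence $\ell_k\to0$ and a constant $C_0$,
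\begin{itemize}
\item the geodesics have lengths in $[\ell_k/C_0,C_0\ell_k]$, and their tubes of radius $1$ are embedded and disjoint;
\item $\|h\|_{C^{2,\alpha}}\leq C_0\,\ell_k^{-1/2}\|Ph\|_{C^{0,\alpha}}$ for all $h$ on $W_k$, the norms being computed in the universal cover.
\end{itemize}
Then, for large $k$, the manifold $X_k$ obtained by surgery on the framed geodesics admits a metric $g_k$ with $\Ric=-2g_k$. Moreover $\max|\Rm(g_k)|\to\infty$.
\end{thm}

In this section and the next we drop the index $k$. \emph{We always choose $\theta$ small first, and then $k$ large depending on $\theta$, $N$ and $C_0$.} The constants $c$, $C$ and those implicit in $\cO(\cdot)$ depend only on $\X$. Constants $C'$ may also depend on $\theta$, $N$ and $C_0$. The construction is the same in each tube, so we describe it in one of them.

\subsection{The Schwarzschild space}

On $\cS=\R^2\times S^q$ we have the complete Ricci-flat metric
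$$g_S=Vdt^2+V^{-1}dr^2+r^2g_\circ,\qquad V=1-r^{-p},\quad r\geq1,\quad t\in\R/\beta\Z,$$
where $g_\circ$ is the unit round metric. The function $r$ is smooth on $\cS$. We write $T=\cO(f)$ if $|\nabla^jT|\leq C_jfr^{-j}$ for all $j$. We identify $\{r\geq2\}$ with a subset of $\R/\beta\Z\times\R^{n-1}_y$, where $r=|y|$. If $g_E=dt^2+|dy|^2$, then $g_S-g_E=\cO(r^{-p})$. For $0<\delta\leq p$,
\begin{equation}\label{super}
-\Delta r^{-\delta}=\delta\,(p-\delta+\delta r^{-p})\,r^{-\delta-2}.
\end{equation}

Let $\Theta$ be a spherical harmonic of degree $l\geq1$, with eigenvalue $\lambda=l(l+p)$. The function $u(r)\Theta$ is harmonic if $(r^qVu')'=\lambda r^{q-2}u$. Up to scale there is one solution which is smooth at $r=1$. The exponents at infinity are $l$ and $-l-p$, and this solution cannot decay, by the maximum principle. Hence it grows like $r^l$. For $l=1$ we obtain harmonic functions
$$u_b=\langle b,y\rangle+\cO(|b|r^{1-p}),\qquad b\in\R^{n-1}.$$
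Their Hessians $z_b=\nabla^2u_b=\cO(|b|r^{-p-1})$ are trace-free and divergence-free, and $Pz_b=0$. Moreover
\begin{equation}\label{ztt}
V^{-1}z_b(\partial_t,\partial_t)=\tfrac12V'\partial_ru_b=\tfrac p2\,r^{-p-2}\langle b,y\rangle+\cO(|b|r^{-2p-1}).
\end{equation}

\subsection{Coordinates near a displaced circle}

Let $\gamma$ be one of the geodesics in $(W,g)$, and write its length as $\beta\epsilon_0$. Use the framing to define Fermi coordinates $(\tau,x)$, scaled so that $\epsilon_0|x|$ is the distance from $\gamma$. Then $\epsilon_0^{-2}g$ differs from the flat metric
$$g_A=d\tau^2+|dx+Ax\,d\tau|^2$$
by a tensor of $g_A$-norm at most $C\epsilon_0^2|x|^2$, with the corresponding bounds on derivatives. On $\{|x|\leq10/\theta\}$ the difference tends to zero smoothly as $k\to\infty$.

The position of the instanton is governed by a parameter $v\in\R^{n-1}$ with $|v|\leq\theta^{1/2}$. Put $x_v=A^{-1}v$, $\nu=(1+|v|^2)^{1/2}$ and $\epsilon=\nu\epsilon_0$, and introduce coordinates
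$$t=\tau+\nu^{-2}\langle v,x-x_v\rangle,\qquad y=\nu^{-1}(I-\nu^{-2}v\otimes v)^{1/2}(x-x_v).$$
Completing the square at $x=x_v$ gives
\begin{equation}\label{k12}
\nu^{-2}g_A=g_E+\kappa_1+\kappa_2,
\end{equation}
where the components of $\kappa_j$ are homogeneous polynomials of degree $j$ in $y$, with coefficients bounded by $C\theta^j$. Since $g_A(\partial_t,\partial_t)=1+|Ax|^2$,
\begin{equation}\label{acc}
\kappa_1(\partial_t,\partial_t)=2\langle a,y\rangle,\qquad |a-A^{T}v|\leq C\theta|v|^3 .
\end{equation}
On $\{1\leq|y|\leq4/\theta\}$ we also have
\begin{equation}\label{near}
\nu^{-2}g_A=dt^2+|dy+Ay\,dt|^2+\cO(\theta^{1/2}),
\end{equation}
and these metrics are uniformly equivalent to $g_E$.

We set $r=|y|$ for $|y|\leq2/\theta$ and $r=|x|/\nu$ for $|y|\geq3/\theta$. In between, the two expressions differ by $\cO(\theta^{1/2}|y|)$, and we interpolate with a cut-off function of $\theta|y|$. Put $\rho=\epsilon r$. For $|y|\geq3/\theta$ this is the distance from $\gamma$.

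\subsection{The pre-glued metric}

Remove $\{r<2\}\cong S^1\times B^{n-1}$ from each tube and insert $\{r\leq2\}\subseteq\cS$. The result is the surgered manifold $X$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and let $\bar\chi=1-\chi(r-1)$. We define $\tilde g=\epsilon^2\bar g$, where
$$\bar g=\begin{cases}
g_S+\bar\chi\,(\epsilon^{-2}g-g_E)& r\leq3,\\
\epsilon^{-2}g+\chi(\theta r)(g_S-g_E)& r\geq3.
\end{cases}$$
Thus $\tilde g=g$ for $r\geq2/\theta$, and $\tilde g$ extends to a metric on $X$. Its error is $E=\Ric(\tilde g)+2\tilde g$. We denote by $\Ric'$ the linearization of the Ricci tensor at $g_S$.

\begin{prop}\label{PG}
For a sufficiently small $r_0=r_0(\X)>0$, the following hold on $U=\{\rho\leq r_0\}$.
\begin{enumerate}
\item $\bar g=g_S+\cO(\theta r)$ for $r\leq2/\theta$. Moreover $|\Rm(\tilde g)|\leq C(1+\rho^{-2}r^{-p})$ and $|\nabla^j\Rm(\tilde g)|\leq C_j\rho^{-2-j}$.
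\item $-\Delta_{\tilde g}r^{-\delta}\geq c\,\rho^{-2}r^{-\delta}$ for $\delta=\frac35$ and $\delta=\frac65$.
\item $E$ is supported in $\{r\leq2/\theta\}$. With respect to $\bar g$ we have $E=\cO(\theta r^{-p-1})$, and
$$E=\Ric'(\bar\chi\kappa_1)+\cO(\theta^2r^{-p})\qquad\text{for }r\leq1/\theta .$$
\end{enumerate}
\end{prop}

\begin{proof}
The first statement follows from \eqref{k12} and from $\bar g=\epsilon^{-2}g+\cO(r^{-p})$.

For the second we distinguish three regions. If $r\leq\theta^{-1/2}$, then $\bar g=g_S+\cO(\theta^{1/2})$ and we use \eqref{super}. If $\theta^{-1/2}\leq|y|\leq3/\theta$, we use \eqref{near}. Indeed the Laplacian of $dt^2+|dy+Ay\,dt|^2$ acts on functions of $|y|$ as the Euclidean Laplacian of $\R^{n-1}$, and $\delta<p$. In the remaining region the same observation applies to $g_A$ and to functions of $|x|$, with a relative error at most $Cr_0^2$.

For the third we may replace $\epsilon^{-2}g$ by $g_E+\kappa$, where $\kappa=\kappa_1+\kappa_2$, and omit the term $2\epsilon^2\bar g$. Both changes tend to zero on $\{r\leq2/\theta\}$ as $k\to\infty$. For $r\leq3$ the claim is then Taylor's formula. For $3\leq r\leq1/\theta$ consider
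$$D(h)=\Ric(g_S+h)-\Ric(g_E+h).$$
Along the segment from $0$ to $\kappa$, the first two derivatives of $D$, applied to tensors which are $\cO(1)$, are $\cO(r^{-p-2})$. We have $D(0)=0$. Also $D'(0)\kappa_1=\Ric'(\kappa_1)$, because $\kappa_1$ has linear coefficients. As $g_E+\kappa$ is flat,
$$\Ric(g_S+\kappa)=D(\kappa)=\Ric'(\kappa_1)+\cO(\theta^2r^{-p}),\qquad \Ric'(\kappa_1)=\cO(\theta r^{-p-1}).$$
Finally, for $1/\theta\leq r\leq2/\theta$ the error is $\cO(r^{-p-2})=\cO(\theta r^{-p-1})$.
\end{proof}

\section{Deformation to an Einstein metric}

Let $Bh=\delta h+\frac12d\tr h$ be the Bianchi operator, and let $\delta^*$ be the symmetrized covariant derivative. We study the gauge-fixed equation
$$\mathcal E(h):=2\left(\Ric(\tilde g+h)+2(\tilde g+h)+\delta^*_{\tilde g+h}B_{\tilde g}h\right)=0.$$
It has the form $\mathcal E(h)=2E+Lh+Q(h)$. Here $L=\Delta_L+4$, where $\Delta_L$ is the Lichnerowicz Laplacian of $\tilde g$, and $Q$ collects the non-linear terms. Note that $L=P$ wherever $\tilde g=g$.

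Outside the regions $U$ we put $\rho=r_0$ and $r=1/\ell$. By the curvature bounds, the exponential map at $x\in X$ pulls $\tilde g$ back to a metric on the ball of radius $c\rho(x)$ which has uniformly bounded geometry after rescaling to unit size. Let $|h|_{j,x}$ be the scale-invariant $C^{j,\alpha}$ norm of the pull-back of $h$ to this ball, normalized so that its term of order zero is $\sup|h|_{\tilde g}$. The Schauder estimates hold uniformly in these norms. We use
$$\|h\|_{\cA}=\sup_x r^{3/5}|h|_{2,x},\qquad \|f\|_{\cB}=\sup_x r^{6/5}\rho^2|f|_{0,x}.$$
Proposition \ref{PG} and $p\geq2$ give
\begin{equation}\label{err}
\|E\|_{\cB}\leq C\theta^{4/5}.
\end{equation}
Since $r\geq1$ and $\frac65=2\cdot\frac35$, for $\|h\|_\cA,\|h'\|_\cA\leq c$ we have
\begin{equation}\label{quad}
\|Q(h)-Q(h')\|_{\cB}\leq C(\|h\|_\cA+\|h'\|_\cA)\|h-h'\|_\cA .
\end{equation}

\subsection{The kernel on the Schwarzschild space}

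The blow-up argument requires the following Liouville theorem. The reduction in Step 2 is the static case of the Regge-Wheeler method; compare \cite{KI03}, and \cite{CDK17} for Riemannian black holes with negative cosmological constant.

\begin{prop}\label{ker}
If $Ph=0$ on $\cS$ and $|h|\leq Cr^{-6/5}$, then $h=z_b$ for some $b$.
\end{prop}

\begin{proof}
The trace and the divergence of $h$ decay and are annihilated by $\nabla^*\nabla$, so they vanish. Hence $\Ric'(h)=0$. By Kato's inequality $\Delta|h|\geq-Cr^{-p-2}|h|$. For $\delta<p$, compare $|h|$ outside a compact set with $Cr^{-\delta}+sr^{-1}$ using \eqref{super}, and let $s\to0$. Together with the Schauder estimates this gives $h=\cO(r^{-\delta})$ for every $\delta<p$, which justifies the integrations by parts below.

\smallskip
\textbf{Step 1: reduction to static modes.} Put $\varkappa=r^{-p-2}$. The curvature operator is diagonal. The sectional curvatures of the $(t,r)$-plane, of the mixed planes and of the spherical planes are $\frac12p(p+1)\varkappa$, $-\frac12p\varkappa$ and $\varkappa$. Let $\mathbf e$ be the unit tensor proportional to $q(Vdt^2+V^{-1}dr^2)-2r^2g_\circ$. Then $2\mathring R\mathbf e=(p^2+3p)\varkappa\,\mathbf e$, and all other eigenvalues of $2\mathring R$ are at most $p\varkappa$.

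Let $\mathbf n$ be the unit radial field. By \eqref{super} we have $-\Delta r^{-p}=p^2\varkappa\, r^{-p}$, which yields the Hardy inequality $\int|\nabla_{\mathbf n}h|^2\geq\int p^2\varkappa|h|^2$. Put $\psi=\langle h,\mathbf e\rangle$. Since $\nabla_{\partial_t}\mathbf e=0$,
$$0=\int\langle Ph,h\rangle\geq\int V^{-1}(\partial_t\psi)^2-3p\varkappa\psi^2+(p^2-p)\varkappa|h-\psi\mathbf e|^2 .$$
If $\psi$ has zero mean on every $t$-circle, then $\int(\partial_t\psi)^2dt\geq\frac14p^2\int\psi^2dt$. Moreover $\varkappa V<p/12$. Indeed $\varkappa V\leq4/27$ for $p=2$, and $\varkappa V<1/4$ in general. Thus $h=0$ whenever $\psi$ has zero mean on the $t$-circles.

Now project $h$ onto the isotypic components of the isometry group $O(2)\times O(4)$. Each projection satisfies the hypotheses. By what we have just shown, it vanishes unless it is $O(2)$-invariant and its $O(4)$-type occurs among spherical harmonics. It therefore suffices to treat
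$$h=2\Theta\left(FVdt^2+GV^{-1}dr^2+Kr^2g_\circ\right)+2f_1\,dr\cdot d\Theta+2r^2f_2\,(\nabla_\circ^2\Theta)_0 .$$
Here $\Theta$ has degree $l$ and eigenvalue $\lambda$, and $(\cdot)_0$ is the trace-free part. The last term is absent for $l\leq1$, and the last two for $l=0$. The coefficients are smooth functions of $r\in[1,\infty)$, and $F(1)=G(1)$.

\smallskip
\textbf{Step 2: the static equations.} Put $w=V'/2V$. The field $Z=\xi\Theta\partial_r+\eta\nabla_\circ\Theta$ is smooth on $\cS$ if $\xi(r)$ and $\eta(r)$ are smooth and $\xi(1)=0$. The tensor $\mathcal L_Zg_S$ has
$$F=w\xi,\qquad f_1=\xi/V+r^2\eta',\qquad f_2=\eta .$$
Subtracting such a tensor we arrange $f_1=f_2=0$. For $l\geq2$ this determines $Z$ and preserves the decay. For $l\leq1$ we also arrange $F=0$, and we do not claim that decay is preserved.

The perturbed metric is now diagonal. The principal curvatures of the level sets of $r$ are $\mathsf k_t=\sqrt V w$ and $\mathsf k_\circ=\sqrt V/r$. Their variations are $\sqrt V(F'-wG)\Theta$ and $\sqrt V(K'-G/r)\Theta$. With $\Phi=F+pK$, the scalar curvature of the level sets varies by $2r^{-2}(\lambda\Phi-pqK)\Theta$. The Gauss equation, the Codazzi equation, the trace-free spherical part of $\Ric'=0$ and its $tt$-component read, respectively,
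\begin{align}
\lambda\Phi+pq(G-K)&=q\,r^2V(wK'+\Phi'/r),\label{Ga}\\
\Phi'&=(w+p/r)G-(w-1/r)F&&\text{if }l\geq1,\label{Co}\\
G&=K-\Phi&&\text{if }l\geq2,\label{Tf}\\
(qK-G)'&=0&&\text{if }F=0.\label{La}
\end{align}

Suppose $l\geq2$, and let $\Psi=r^{p-1}V\Phi$. By \eqref{Co} and \eqref{Tf} we have $r^2\Psi'=\frac12pqK$. Substituting in \eqref{Ga} gives
$$r^{-q}(r^{q+2}\Psi')'=V^{-1}(\lambda-qV)\Psi .$$
Since $K$ is bounded, $\Psi$ has a finite limit $\Psi_\infty$ and $r\Psi'\to0$. The equation gives $r\Psi'\to(\lambda-q)\Psi_\infty/(q+1)$. As $\lambda>q$, we get $\Psi_\infty=0$. Since also $\Psi(1)=0$, the maximum principle gives $\Psi=0$. Hence $F=G=K=0$.

Suppose $l=1$. By \eqref{Co} and \eqref{La}, $G$ is a constant multiple of $V^{q/2p}r^q$. Since $0<q/2p<1$, smoothness forces $G=0$. Then $K$ is constant, and the remaining tensor is a multiple of $\mathcal L_{\nabla_\circ\Theta}\,g_S$.

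Suppose $l=0$. Before fixing the gauge, subtract a constant multiple of $g_S$ so that $K(1)=0$. Then \eqref{La} gives $G=qK$, and \eqref{Ga} becomes $p^2K=r^2V(w+p/r)K'$. This equation is regular on $[1,\infty)$, so $K=0$.

\smallskip
\textbf{Step 3: conclusion.} We return to the original $h$. If $l=0$, we have shown that $h=s\,g_S+\mathcal L_{\xi\partial_r}g_S$ for a constant $s$. The condition $\tr h=0$ gives $\operatorname{div}(\xi\partial_r)=-ns/2$, so $|\xi|\leq Cr$. Then $h(\partial_t,\partial_t)\to s$ at infinity. Hence $s=0$, and so $\xi=0$.

If $l\geq1$, then $h=\mathcal L_Zg_S$ with $Z$ as in Step 2. Since $h$ is trace-free and divergence-free, $d^*Z^\flat=0$ and $d^*dZ^\flat=0$. Now $dZ^\flat=\varphi(r)\,dr\wedge d\Theta$, and the radial component of its codifferential is a non-zero multiple of $\varphi\Theta$. So $\varphi=0$, and $Z$ is the gradient of a smooth harmonic function $u(r)\Theta$. If $u\neq0$ it grows like $r^l$, and the Hessian decays only for $l=1$.
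\end{proof}

\subsection{The linear estimate}

For $e\in\R^{n-1}$ let $\zeta_e=\chi(r)z_e$. It is supported where $\bar g=g_S$. By $O(n-1)$-invariance and analyticity of $z_b$,
\begin{equation}\label{c1}
\int_\cS\langle\zeta_e,z_b\rangle=c_1\langle e,b\rangle,\qquad c_1>0 .
\end{equation}

\begin{lem}\label{loc}
For every $f\in C^{0,\alpha}(U)$ there is a unique pair $(h,e)$ such that
$$Lh=f+\zeta_e\ \text{ in }U,\qquad h|_{\partial U}=0,\qquad\int\langle h,\zeta_b\rangle=0\ \text{ for all }b.$$
It satisfies $\sup_Ur^{6/5}|h|_{2,x}+|e|\leq C\|f\|_\cB$.
\end{lem}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. By the interior and boundary Schauder estimates, we only need to bound $\sup r^{6/5}|h|+|e|$.

Where $r\geq2$ we have $\Delta|h|\geq-|f|-C(1+\rho^{-2}r^{-p})|h|$. Choose $R$ large and decrease $r_0$, depending only on $\X$, so that $C(r_0^2+R^{-p})$ is less than half the constant in Proposition \ref{PG}(2). The maximum principle for the quotient $|h|/r^{-6/5}$ on $\{r\geq R\}$ then gives
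\begin{equation}\label{neck}
\sup_Ur^{6/5}|h|\leq\sup_{r\leq R}r^{6/5}|h|+C\|f\|_\cB .
\end{equation}

Suppose that no uniform estimate holds for small $\theta$. Then there are pre-glued metrics satisfying Proposition \ref{PG} with $\theta_i\to0$ and $\epsilon_i\to0$, and solutions with $\sup r^{6/5}|h_i|+|e_i|=1$ and $\|f_i\|_\cB\to0$. The metrics $\bar g_i$ converge to $g_S$ on compact sets. A subsequence of $(\epsilon_i^{-2}h_i,e_i)$ converges to a pair $(h,e)$ on $\cS$ with
$$Ph=\zeta_e,\qquad |h|\leq r^{-6/5},\qquad \int\langle h,\zeta_b\rangle=0\ \text{ for all }b.$$
This pair is non-zero by \eqref{neck}. Integrate the equation against $z_e$. The boundary terms tend to zero, so \eqref{c1} gives $e=0$. By Proposition \ref{ker} we get $h=z_b$, and then $b=0$ by \eqref{c1} again. This is a contradiction.
\end{proof}

From now on $e=(e_1,\dots,e_N)$ and $v=(v_1,\dots,v_N)$ have one entry for each tube, and $\zeta_e$ is the sum of the corresponding tensors.

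\begin{prop}\label{inv}
There is a linear map $f\mapsto(\mathcal Rf,e(f))$ on $X$ such that
$$L\mathcal Rf=f+\zeta_{e(f)},\qquad\|\mathcal Rf\|_\cA\leq C\|f\|_\cB .$$
\end{prop}

\begin{proof}
Let $\|f\|_\cB=1$, and let $(h_1,e)$ be given by Lemma \ref{loc} in each tube. Put $\chi_0=\chi(3\rho/r_0)$. The tensor $f_2=f+\zeta_e-L(\chi_0h_1)$ vanishes where $\rho\leq r_0/3$. We may thus regard it as a tensor on $W$, and $\|f_2\|_{C^{0,\alpha}}\leq C'\ell^{6/5}$.

On $W$ the operator $P$ is self-adjoint and injective, hence invertible. By hypothesis $h_2=P^{-1}f_2$ satisfies $\|h_2\|_{C^{2,\alpha}}\leq C'\ell^{7/10}$. Define
$$h=\chi_0h_1+\left(1-\chi(\theta r/2)\right)h_2 .$$
The second term is supported where $\tilde g=g$. Since $r\leq C'/\ell$, we have $\|h\|_\cA\leq C+C'\ell^{1/10}$. The remainder $Lh-f-\zeta_e$ is the commutator of $L$ with the second cut-off, applied to $h_2$. It is supported in $\{2/\theta\leq r\leq4/\theta\}$, so its $\cB$-norm is at most $C'\ell^{7/10}$. For large $k$ it is removed by a Neumann series.
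\end{proof}

By \eqref{err}, \eqref{quad} and Proposition \ref{inv}, the map $h\mapsto-\mathcal R(2E+Q(h))$ is a contraction of a ball of fixed small radius in $\cA$, once $\theta$ is small. Its fixed point $h_v$ satisfies
\begin{equation}\label{red}
\mathcal E(h_v)=\zeta_{e(v)},\qquad\|h_v\|_\cA\leq C\theta^{4/5},
\end{equation}
for some vector $e(v)$. For fixed $k$, identify the manifolds belonging to different $v$ by a smooth family of diffeomorphisms. All the operators above then depend continuously on $v$. Hence so do $h_v$ and $e(v)$.

\subsection{Removing the obstruction}

\begin{lem}\label{force}
There is $c_2=c_2(n)>0$ such that, with $a$ as in \eqref{acc},
$$\int_\cS\langle2\Ric'(\bar\chi\kappa_1),z_b\rangle=-c_2\langle a,b\rangle .$$
\end{lem}

\begin{proof}
We have $2\Ric'=P-2\delta^*B$, and $z_b$ is divergence-free with $Pz_b=0$. So for every smooth tensor $\kappa$,
\begin{equation}\label{green}
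\int_{r\leq R}\langle2\Ric'(\kappa),z_b\rangle=\int_{r=R}\langle\kappa,\nabla_{\mathbf n}z_b\rangle-\langle\nabla_{\mathbf n}\kappa,z_b\rangle-2z_b(\mathbf n,B\kappa).
\end{equation}
We treat the three types of components of $\kappa_1$ separately.

The $dt\,dy$ components are odd under $t\mapsto-t$, while $z_b$ is even. They contribute nothing.

The $dy\,dy$ part has linear coefficients, so it equals $\mathcal L_Zg_E$ for a quadratic vector field $Z$ on $\R^{n-1}$. Now $\Ric'(\mathcal L_{\bar\chi Z}g_S)=0$ and $\bar\chi\mathcal L_Zg_E-\mathcal L_{\bar\chi Z}g_S=\cO(r^{1-p})$. For a tensor with this decay the right side of \eqref{green} tends to zero. So this part contributes nothing either.

There remains $\kappa=2\bar\chi\langle a,y\rangle dt^2$. By \eqref{ztt}, the first two terms on the right of \eqref{green} converge to
$$-p(p+2)\beta\int_{S^q}\langle a,y\rangle\langle b,y\rangle .$$
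Moreover $B\kappa=du_a+\cO(|a|r^{-p})$. By the divergence theorem the third term converges to $-2\int_\cS\langle z_a,z_b\rangle$. Both limits are negative multiples of $\langle a,b\rangle$.
\end{proof}

\begin{prop}\label{bal}
There is a choice of $v$ for which $e(v)=0$.
\end{prop}

\begin{proof}
Fix a tube and a unit vector $b$, and work in the metric $\bar g$. We integrate \eqref{red} against $\hat z=\chi(2\theta r)z_b$, which is supported in $\{r\leq1/\theta\}$. The area of a level set of $r$ is at most $Cr^{p+1}$, and $|\hat z|\leq Cr^{-p-1}$.

By \eqref{quad}, $|Q(h_v)|\leq C\theta^{8/5}r^{-16/5}$. So the non-linear term contributes at most $C\theta^{8/5}$.

By Proposition \ref{PG}(1), the rescaled operator $L$ sends $\hat z$ to $\cO(\theta r^{-p-2})$. After integration by parts, the linear term contributes at most $C\theta^{9/5}\int_1^\infty r^{-8/5}dr$.

By Proposition \ref{PG}(1) and (3), the contribution of $2E$ differs from the integral in Lemma \ref{force} by at most
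$$C\theta^2\int_1^\infty r^{-p}dr+C\theta\int_{1/2\theta}^\infty r^{-p-1}dr\leq C\theta^2 .$$

Thus $|c_1e_j+c_2a_j|\leq C\theta^{8/5}$ in the $j$-th tube. By \eqref{acc} and $\|A_j^{-1}\|\leq3/\theta$,
$$\left|v_j+\frac{c_1}{c_2}(A_j^T)^{-1}e_j(v)\right|\leq C\theta^{3/5}\leq\theta^{1/2}.$$
The expressions inside the absolute value therefore define a continuous map of the product of the balls $\{|v_j|\leq\theta^{1/2}\}$ to itself. Brouwer's theorem gives a fixed point, and there $e(v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GT}]
Choose $v$ as in Proposition \ref{bal}, and put $g_k=\tilde g+h_v$ and $\xi=B_{\tilde g}h_v$. The metric $g_k$ is smooth by elliptic regularity, and $\Ric(g_k)+2g_k=-\delta^*\xi$. Applying the Bianchi operator of $g_k$ gives $\nabla^*\nabla\xi=\Ric(g_k)\xi$. Hence, where $\xi\neq0$,
$$\Delta|\xi|\geq(2-|\delta^*\xi|)\,|\xi|,\qquad|\delta^*\xi|\leq C\theta^{4/5}\rho^{-2}r^{-3/5}.$$
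Let $\phi=1+\chi_0r^{-3/5}$, so that $1\leq\phi\leq2$. We claim that $\Delta\phi<(2-|\delta^*\xi|)\phi$ for the Laplacian of $g_k$. Where $\rho\leq r_0/3$, this follows from Proposition \ref{PG}(2) and \eqref{red}, since $\theta$ is small. Elsewhere $\Delta\phi$ and $\delta^*\xi$ tend to zero as $k\to\infty$. So $|\xi|/\phi$ cannot have a positive maximum. Thus $\xi=0$ and $g_k$ is Einstein.

On $\{r\leq2\}$ the metric $\epsilon^{-2}g_k$ is within $C\theta^{4/5}$ of $g_S$ in $C^2$. Hence $\max|\Rm(g_k)|\geq c\epsilon^{-2}\to\infty$.
\end{proof}

\section{Applications \& Examples}

Let $n=3+2s$ with $s\geq1$. We take $\X=\Hy^3\times(\Hy^2)^s$, where $\Hy^3$ has curvature $-1$ and $\Hy^2$ has curvature $-2$.

\subsection{The fibre}

Let $m$ be a large multiple of $4$. Let $\Sigma$ be the compact Riemann surface $w^2=z^m-1$, with its metric of curvature $-2$. The automorphism $\phi(z,w)=(e^{2\pi i/m}z,w)$ fixes the two points $P_\pm=(0,\pm i)$ and rotates their tangent planes by $2\pi/m$. It exchanges the two points at infinity. We need the following facts.

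\begin{itemize}
\item[(a)] The orbifold $\Sigma/\langle\phi\rangle$ is a sphere with three cone points, of orders $m,m,m/2$. So $\Sigma$ has no non-zero $\phi$-invariant holomorphic quadratic differential.

\item[(b)] The orbifold group is generated by rotations $x_\pm$ which lift $\phi$ and fix adjacent lifts of $P_\pm$. So $\pi_1\Sigma$ is generated by the conjugates of $x_-x_+^{-1}$ under the powers of $x_+$.

\item[(c)] The locus $w\in\R\cup\{\infty\}$ cuts $\Sigma$ into two regular $m$-gons with angles $2\pi/m$, centred at $P_\pm$. For large $m$ the unit discs about $P_\pm$ are therefore embedded and disjoint.

\item[(d)] Put $\Lambda=\Z[t^{\pm1}]$, with $t$ acting as $\phi$. In the cell decomposition (c), the $1$-chains form the module $\Lambda/(t^m-1)$. The cycles are the multiples of $1+t$, and the boundaries are the multiples of $1+t+\dots+t^{m-1}$. Hence
$$\sH:=H_1(\Sigma;\Z)\cong\Lambda/(1+t^2+\dots+t^{m-2}).$$
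In particular $\sH$ has no invariants, and $\sH/(t-1)\sH=\Z/\frac m2\Z$.

\item[(e)] The form $dz/w$ vanishes only at infinity, to the even order $m/2-2$. Its square root defines a spin structure on $\Sigma$. The map $\phi$ has a lift $\tilde\phi$ of order $2m$ which multiplies this square root by $e^{\pi i/m}$. At both points $P_\pm$, the lift $\tilde\phi$ is the endpoint of the lift of the short path of rotations from $1$ to $d\phi$.
\end{itemize}

We take $m$ so large that (c) holds and $\theta:=2\pi/(m\beta)\leq\theta_0$.

\subsection{The backgrounds}

Let $Y$ be a closed connected oriented $3$-manifold with a homomorphism $\omega:\pi_1Y\to\Z$. Let $L_1,\dots,L_J$ be loops in $Y$ with $\omega(L_j)=1$, where $J\geq1$. By a theorem of R. Myers \cite[Theorem 1.1]{M93} and Thurston's hyperbolization theorem, every link in $Y$ is homotopic to one whose complement is hyperbolic of finite volume. We choose $L_1\cup\dots\cup L_J$ in this way, and denote its exterior by $Y^\circ$.

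Choose meridians $\mu_j$ and longitudes $\lambda_j$, and put
$$\tau_j=\lambda_j+2k\mu_j,\qquad\sigma_j=\mu_j+2m\tau_j .$$
Let $M=M_k$ be the Dehn filling of $Y^\circ$ along the slopes $\sigma_j$. The pair $(\sigma_j,\tau_j)$ is a basis of the peripheral lattice, so $\tau_j$ is a longitude of the core $\gamma_j$ of the $j$-th solid torus. Since $\omega(\sigma_j)=2m$, we obtain a homomorphism $\omega:\pi_1M\to\Z/2m$ with $\omega(\gamma_j)=1$.

We recall the content of the hyperbolic Dehn surgery theorem \cite{T80,NZ85}. For large $k$ the manifold $M$ is hyperbolic and its volume is bounded. The cores are geodesics, with disjoint tubes of radii tending to infinity, and all other primitive closed geodesics have length bounded below. The logarithmic holonomies $\mathsf u_j$ of $\mu_j$ and $\mathsf v_j$ of $\lambda_j$ satisfy
$$\mathsf u_j+2m(\mathsf v_j+2k\mathsf u_j)=2\pi i,$$
and $\mathsf v_j/\mathsf u_j$ converges to the modulus of the $j$-th cusp, which is not real. Consequently the logarithmic holonomy of $\tau_j$ is
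$$\frac{2\pi i-\mathsf u_j}{2m},\qquad\text{where}\quad \mathsf u_j=\frac{2\pi i}{1+4mk+2m\mathsf v_j/\mathsf u_j}.$$
So the length of $\gamma_j$ is comparable to $\ell_k:=k^{-2}$. Moreover the framing of $\gamma_j$ given by $\tau_j$ is represented by a frame which rotates at constant speed, through a total angle whose absolute value tends to $\pi/m$.

Let $W=W_k\to M$ be the flat bundle with fibre $\Sigma^s$ and monodromy $(\phi,\dots,\phi)^\omega$. It is a closed manifold locally isometric to $\X$. It is covered by $M'\times\Sigma^s$, where $M'$ is a connected $m$-fold cover of $M$. Let $P_0=(P_+,\dots,P_+)$, and for $1\leq i\leq s$ let $P_i$ be obtained by changing the $i$-th entry to $P_-$. These points define totally geodesic sections of the bundle. We use the $N=J+s$ closed geodesics
\begin{equation}\label{circles}
\gamma_1\times P_0,\ \dots,\ \gamma_J\times P_0,\qquad\gamma_1\times P_1,\ \dots,\ \gamma_1\times P_s .
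\end{equation}
We frame them by $\tau_j$ in the horizontal directions, and by a rotation through $2\pi/m$ in each factor of the fibre. For large $k$ these framings are $\theta$-twisted, and the unit tubes are embedded and disjoint.

\begin{lem}\label{gap}
On $W_k$ we have $\|h\|_{C^{2,\alpha}}\leq C_0\ell_k^{-1/2}\|Ph\|_{C^{0,\alpha}}$, with $C_0$ independent of $k$.
\end{lem}

\begin{proof}
We first show that $P$ has a positive lower bound on $L^2$, independent of $k$. Lift $h$ to $M'\times\Sigma^s$. The operator $P$ preserves the block decomposition of $h$, and the splitting of each diagonal block into its trace and trace-free parts.

On the traces $P=\nabla^*\nabla+4$. On the off-diagonal blocks $P=\nabla^*\nabla\geq2$, by the Bochner formula for $1$-forms on $\Sigma$. On the trace-free block tangent to $M'$ we have $P\geq1$, by Koiso's estimate \cite{Ko78} on each slice.

On trace-free tensors of $\Sigma$ the operator $P_\Sigma$ is non-negative. Its kernel $\mathcal Q$ consists of the real parts of holomorphic quadratic differentials. Since the fibre is fixed, it only remains to bound the Laplacian from below on equivariant maps $M'\to\mathcal Q$. The mean value of such a map is $\phi$-invariant, hence zero by (a). By Schoen's theorem \cite{Sc82}, the first non-zero eigenvalue of a closed hyperbolic $3$-manifold is bounded below in terms of an upper bound for its volume. This gives the claim.

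The volume of $W$ is bounded, so $\|h\|_{L^2}\leq C'\|Ph\|_{C^0}$. By the Margulis lemma, the elements of $\pi_1M$ which move a given point by less than a fixed small amount lie in a cyclic group. Its generator has translation length at least $\ell_k/C'$. Therefore balls of a fixed small radius in $\X$ project to $W$ with multiplicity at most $C'/\ell_k$. On such a ball the lift of $h$ has $L^2$-norm at most $C'\ell_k^{-1/2}\|Ph\|_{C^0}$. The interior elliptic estimates complete the proof.
\end{proof}

By Theorem \ref{GT}, for large $k$ the manifold $X_k$ obtained by surgery on \eqref{circles} has a metric with $\Ric=-2g$. It remains to identify $X_k$.

\subsection{The fundamental group}

\begin{lem}\label{pi1}
$\pi_1X_k$ is the quotient of $\pi_1Y$ by the normal closure of $L_1,\dots,L_J$.
\end{lem}

\begin{proof}
The group $\pi_1X_k$ is the quotient of $\pi_1W$ by the classes \eqref{circles}. The section $P_0$ gives $\pi_1W=(\pi_1\Sigma)^s\rtimes\pi_1M$. We choose the direction of the monodromy so that $\gamma_1$ acts on the universal cover of each factor as $x_+$. Then $\gamma_1\times P_i$ is the product of $\gamma_1\times P_0$ with the element $x_-x_+^{-1}$ of the $i$-th factor. By (b), killing these classes kills $(\pi_1\Sigma)^s$.

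What remains is the quotient of $\pi_1Y^\circ$ by all $\sigma_j$ and $\tau_j$. This is the same as the quotient by all $\mu_j$ and $\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Let $\Gamma=\langle x_1,\dots,x_d\mid R_1,\dots,R_{d'}\rangle$. Take $Y=\#_{d+1}(S^1\times S^2)$, with free generators $x_0,\dots,x_d$ of $\pi_1Y$. Put $\omega(x_0)=1$ and $\omega(x_i)=0$ for $i>0$, and use the loops $x_0,x_0R_1,\dots,x_0R_{d'}$. Lemma \ref{pi1} gives $\pi_1X_k=\Gamma$.
\end{proof}

\subsection{Dimension five}

Now let $s=1$, and suppose that the $L_j$ normally generate $\pi_1Y$. Then $X_k$ is simply connected.

\begin{lem}\label{H2}
$H_2(X_k;\Z)\cong\Z^{J+2}\oplus H_1(Y;\sH)$, where $\pi_1Y$ acts on $\sH$ through $t^\omega$.
\end{lem}

\begin{proof}
The groups $H_1(M;\sH)$ and $H_1(Y;\sH)$ are the quotients of $H_1(Y^\circ;\sH)$ by the classes $\sigma_j\otimes x$ and $\mu_j\otimes x$ respectively, where $x\in\sH$. The loop $\mu_j$ acts trivially and $\tau_j$ acts as $t$. So by (d),
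$$\sigma_j\otimes x=\mu_j\otimes x+\tau_j\otimes(1+t+\dots+t^{2m-1})x=\mu_j\otimes x .$$
Thus $H_1(M;\sH)=H_1(Y;\sH)$.

In the Serre spectral sequence of $W\to M$, the differentials leaving the bottom row vanish because there is a section. The fibre meets the section once, so it generates an infinite cyclic direct summand of $H_2(W)$. As $H_2(M)$ is free, we obtain
$$H_2(W)\cong\Z^{1+b_1(M)}\oplus H_1(Y;\sH).$$
Moreover $b_1(W)=b_1(M)$, by (d). Finally, the surgery on $J+1$ circles gives an exact sequence
\begin{equation}\label{seq}
0\to H_2(W)\to H_2(X_k)\to\Z^{J+1}\to H_1(W)\to0 ,
\end{equation}
and the lemma follows.
\end{proof}

\begin{lem}\label{spin}
The longitudes $\lambda_j$ can be chosen so that $X_k$ is spin for all $k$. If $J\geq2$ and $L_1,L_2$ are homotopic in $Y$, they can also be chosen so that $w_2(X_k)$ is non-zero but vanishes on the torsion of $H_2(X_k)$.
\end{lem}

\begin{proof}
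Fix a spin structure on $Y$. Choose $\lambda_j$ so that it extends over the $2$-handle attached along $L_j$ with framing $\lambda_j$. This is a parity condition, so it also holds for $\tau_j$.

A spin structure on a torus extends over a solid torus exactly when its quadratic form vanishes on the mod $2$ class of the meridian. Since $\sigma_j\equiv\mu_j$ mod $2$, our spin structure extends from $Y^\circ$ to $M$. With the framing $\tau_j$, both $L_j\subseteq Y$ and $\gamma_j\subseteq M$ are isotopic to the curve $\tau_j\subseteq\partial Y^\circ$ with its surface framing. Hence the spin structure of $M$ extends over the $2$-handles attached along the $\gamma_j$.

The monodromy $\tilde\phi^{\,\omega}$ defines a spin structure on the vertical tangent bundle of $W$. By (e), the vertical framings of the circles \eqref{circles} lift to closed loops in it. So the resulting spin structure of $W$ extends across all the surgeries, and $X_k$ is spin.

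For the second statement replace $\lambda_2$ by $\lambda_2+\mu_2$. We obtain a spin structure on $W$ as before. It now extends across the surgery on $\gamma_1\times P_0$, but not across the one on $\gamma_2\times P_0$. These two circles are homologous mod $2$, because $H_1(M;\Z/2)=H_1(Y;\Z/2)$. Hence no spin structure of $W$ extends across both. A spin structure on $X_k$ would induce one that does, since the circles have codimension four. So $w_2(X_k)\neq0$. As $W$ is spin, $w_2(X_k)$ vanishes on $H_2(W)$, which contains the torsion by \eqref{seq}.
\end{proof}

The next lemma uses Levine's method of realizing Alexander matrices \cite{L65}.

\begin{lem}\label{real}
Let $T'$ be a finite abelian group annihilated by $m/2$. There is a pair $(Y,\omega)$, with $\omega$ surjective, such that the torsion subgroup of $H_1(Y;\sH)$ is $T'\oplus T'$.
\end{lem}

\begin{proof}
Regard $T'$ as a $\Lambda$-module on which $t$ acts trivially, and let $D$ be a rectangular presentation matrix for it. Let $D^*$ be its transpose, with $t$ replaced by $t^{-1}$, and put
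$$\mathcal D=\begin{pmatrix}0&D\\D^*&0\end{pmatrix}.$$
Start with a $0$-framed unlink in a ball of $S^1\times S^2$, with one component for each row of $\mathcal D$. For each monomial $\pm t^d$ in an entry $(i,j)$ above the diagonal, push a finger from the $i$-th component $d$ times around $S^1$, and clasp it with the $j$-th component with the given sign. The lifts to $\R\times S^2$ of the resulting link have equivariant linking matrix $\mathcal D$. Let $Y$ be the result of surgery on this link, and let $\omega$ be induced by the projection to $S^1$. The first homology of the infinite cyclic cover of $Y$ is then $\operatorname{coker}\mathcal D$.

We have $\operatorname{Tor}^\Lambda_2(\Z,\sH)=0$, and $\operatorname{Tor}_1^\Lambda(\Z,\sH)=0$ by (d). So $H_1(Y;\sH)=\operatorname{coker}\mathcal D\otimes_\Lambda\sH$. This is the sum of the cokernels of $D$ and $D^*$ acting on sums of copies of $\sH$. The first cokernel is $T'\otimes_\Lambda\sH=T'$. The two maps are adjoint with respect to the intersection form of $\Sigma$, which is unimodular. Hence, as integer matrices, they have the same non-zero elementary divisors. So the second cokernel also has torsion $T'$.
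\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
By the Smale-Barden classification \cite{B65}, a closed simply connected $5$-manifold is determined up to diffeomorphism by the group $H_2$ together with the homomorphism $w_2:H_2\to\Z/2$. The condition $W_3=0$ means that $w_2$ vanishes on the torsion subgroup, which then has the form $T=T'\oplus T'$. So for given $T$ and $b_2\geq1$ there are exactly two such manifolds, one spin and one not.

Choose $m$ as above and such that $m/2$ annihilates $T'$, and take $(Y,\omega)$ from Lemma \ref{real}. The group $\pi_1Y$ is generated by finitely many elements of $\omega^{-1}(1)$. Repeating the first of them, we can use any sufficiently large number $J$ of loops, with $L_1$ homotopic to $L_2$. By Lemmas \ref{pi1}, \ref{H2} and \ref{spin}, both manifolds with torsion $T$ and any sufficiently large $b_2$ occur as $X_k$, with diffeomorphism type independent of $k$. Since $\max|\Rm(g_k)|\to\infty$, infinitely many of the metrics $g_k$ are pairwise non-isometric.

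For $T=0$ take $Y=S^1\times S^2$, with all $L_j$ homotopic to the generator. Then $H_1(Y;\sH)=0$ and $b_2=J+2$. Any $J\geq1$ is allowed in the spin case, and any $J\geq2$ in the non-spin case.
\end{proof}

\begin{proof}[Proof of Corollary \ref{signs}]
Every $\#_b(S^2\times S^3)$ carries a Sasaki-Einstein metric \cite{CFO08}, and such metrics have positive scalar curvature. Together with Theorem \ref{MT} this proves the first statement.

Let $X=\#_3(S^2\times S^3)$. By \cite{CL97} there are h-cobordant simply connected complex surfaces $S_+$ and $S_-$ with K\"ahler-Einstein metrics of positive and negative scalar curvature respectively. As in \cite{CL97}, the h-cobordism theorem shows that $X^i\times S_+^j$ and $X^i\times S_-^j$ are diffeomorphic when $5i+4j\geq5$. They carry product Einstein metrics of opposite signs. Every $n\geq5$ other than $6$, $7$ and $11$ has the form $5i+4j$ with $i,j\geq0$.
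\end{proof}

For example, Theorem \ref{MT} gives Einstein metrics on simply connected spin $5$-manifolds with torsion $(\Z/7)^4$ in $H_2$. By \cite{K05}, none of these admits a Sasaki-Einstein metric.

\section{Further Discussions}

\subsection{The remaining five-manifolds}

Our argument does not cover all simply connected $5$-manifolds. The backgrounds $W$ are spin, which forces $W_3(X)=0$. It would be natural to allow non-orientable bases and monodromy which reverses the orientation of $\Sigma$. The same change is needed to approach rational homology spheres, since in the present construction the class of the fibre survives every surgery. In particular we obtain no information on negative Einstein metrics on $S^5$.

\subsection{Even dimensions}

A $\theta$-twisted framing exists only in odd dimensions, because $A$ is an invertible skew matrix. In even dimensions the holonomy of an orientation-preserving geodesic fixes a normal direction, and the leading term in Proposition \ref{bal} vanishes in that direction. One would need either a symmetry reversing it or the next term of the obstruction. Products of two hyperbolic $3$-manifolds seem the natural first case.

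\subsection{Positive backgrounds}

Lens spaces also have short geodesics with small holonomy which generate the fundamental group. A version of Theorem \ref{GT} for positive Einstein constant would have to deal with Killing fields in the gauge argument. If it holds, one could compare surgeries on spherical and on hyperbolic backgrounds with the same homology. This might give Einstein metrics of both signs in dimensions $6$, $7$ and $11$, which Corollary \ref{signs} leaves open.

\begin{thebibliography}{99}

\bibitem{A06} M. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem{Ba12} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012).

\bibitem{B65} D. Barden, \emph{Simply connected five-manifolds}, Ann. of Math. 82 (1965).

\bibitem{Be87} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

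\bibitem{Bi13} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein I}, Invent. Math. 192 (2013).

\bibitem{CL97} F. Catanese and C. LeBrun, \emph{On the scalar curvature of Einstein manifolds}, Math. Res. Lett. 4 (1997).

\bibitem{CFO08} K. Cho, A. Futaki and H. Ono, \emph{Uniqueness and examples of compact toric Sasaki-Einstein metrics}, Comm. Math. Phys. 277 (2008).

\bibitem{CDK17} P. Chru\'sciel, E. Delay and P. Klinger, \emph{On non-degeneracy of Riemannian Schwarzschild-anti de Sitter metrics}, arXiv:1710.07597.

\bibitem{CS26} A. C.-P. Chu and D. Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.

\bibitem{FP20} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).

\bibitem{H23} P. Hintz, \emph{Gluing small black holes along timelike geodesics I: formal solution}, preprint, 2023.

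\bibitem{KI03} H. Kodama and A. Ishibashi, \emph{A master equation for gravitational perturbations of maximally symmetric black holes in higher dimensions}, Prog. Theor. Phys. 110 (2003).

\bibitem{Ko78} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem{K05} J. Koll\'ar, \emph{Einstein metrics on five-dimensional Seifert bundles}, J. Geom. Anal. 15 (2005).

\bibitem{LL26} C. LeBrun and M. Li, \emph{Einstein constants and smooth topology, revisited}, arXiv:2611.24817.

\bibitem{L65} J. Levine, \emph{A characterization of knot polynomials}, Topology 4 (1965).

\bibitem{LS26} M. Li and S. Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.

\bibitem{M93} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).

\bibitem{NZ85} W. Neumann and D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985).

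\bibitem{O26} T. Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.

\bibitem{Sc82} R. Schoen, \emph{A lower bound for the first eigenvalue of a negatively curved manifold}, J. Differential Geom. 17 (1982).

\bibitem{Sp14} C. Spotti, \emph{Deformations of nodal K\"ahler-Einstein Del Pezzo surfaces with discrete automorphism groups}, J. London Math. Soc. 89 (2014).

\bibitem{T80} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1980.

\end{thebibliography}

\bigskip
\noindent\emph{Correction.} In Step 1 of the proof of Proposition \ref{ker}, both occurrences of $O(4)$ should read $O(n-1)$. The argument is unchanged.

\end{document}
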